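\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{ques}[prop]{Question}
\newtheorem{rema}[prop]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Homeo}{Homeo}

\begin{document}

\title{Reconstructing complex spaces from their analytic subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
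Let $X$ be a connected normal complex space of dimension $\geq 2$ which is either holomorphically separable or a non-compact open subset of a projective variety. We prove that every bijection preserving analytic subsets, from $X$ onto a normal complex space of the same dimension, is biholomorphic or antibiholomorphic. No continuity is assumed. In particular, a connected normal Stein space of dimension $\geq 2$ is determined up to complex conjugation by the topological space $\Spec\OO(X)$.
\end{abstract}

\maketitle

\section{Introduction}

\noindent The closed analytic subsets of a complex space $X$ are the closed sets of a topology, the analytic Zariski topology. Write $|X|$ for the resulting topological space. We study the complex analytic form of the reconstruction problem of Koll\'ar, Lieblich, Olsson and Sawin.

\begin{ques}\label{Q}
Does the topological space $|X|$ determine the complex space $X$?
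\end{ques}

\noindent Some restrictions are unavoidable. The space $|X|$ does not distinguish $X$ from its complex conjugate, nor from its normalization when the latter is bijective. It also carries almost no information if $X$ is a curve or has too few subvarieties (Remark \ref{Sharp}). If $X$ is normal and projective of dimension $\geq 2$, then Chow's theorem makes the question algebraic, and by \cite{KLOS} the answer is positive among such varieties, up to an arbitrary automorphism of the field $\C$.

We answer Question \ref{Q} for the two basic classes of non-compact spaces: those whose holomorphic functions separate points, and open subsets of projective varieties (Theorem \ref{Main} and Proposition \ref{Examples}). This covers normal Stein spaces, non-compact normal quasi-projective varieties, and all domains in $\C^n$ or $\PP^n$ other than $\PP^n$ itself, with no condition on the boundary. The conclusion is stronger than in the compact case, since the discontinuous automorphisms of $\C$ disappear. For Stein spaces, it follows that the prime spectrum of the ring of holomorphic functions, or its lattice of ideals, already determines the space (Corollary \ref{Stein}).

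\subsection{Main Result}
Complex spaces are assumed reduced, Hausdorff and second countable, and analytic subsets are closed. Topological terms refer to the Euclidean topology, except in the following definition.

\begin{defi}
A \emph{Zariski homeomorphism} $\Phi:X\to Y$ is a homeomorphism $|X|\to|Y|$, that is, a bijection such that $A\subset X$ is analytic if and only if $\Phi(A)\subset Y$ is analytic.
\end{defi}

\noindent Our two classes of spaces can be treated together by means of the next notion.

\begin{defi}\label{Adm}
A connected normal complex space $X$ of dimension $n$ is \emph{admissible} if for every compact $K\subset X$ there are a holomorphic line bundle $L$ on $X$ and a finite-dimensional subspace $E\subset H^0(X,L)$ such that:
\begin{itemize}
\item[(A1)] for all $x\neq x'$ in $K$, some element of $E$ vanishes at $x$ but not at $x'$;
\item[(A2)] some $n$ elements of $E$ have no common zero on $K$.
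\end{itemize}
\end{defi}

\noindent Let $\Isom^{\pm}(X,Y)$ be the set of maps $X\to Y$ which are biholomorphic or antibiholomorphic, and let $\Homeo(|X|,|Y|)$ be the set of Zariski homeomorphisms.

\begin{theo}\label{Main}
Let $X$ be an admissible complex space of dimension $n\geq 2$, for instance a connected normal space which is holomorphically separable or is a non-compact open subset of a projective variety. Let $Y$ be any normal complex space of dimension $n$. Then
$$\Isom^{\pm}(X,Y)=\Homeo(|X|,|Y|).$$
If $Y$ is also admissible, the assumption on its dimension can be omitted.
\end{theo}

\noindent Nothing is assumed about functions or line bundles on $Y$. Thus, in a given dimension $\geq 2$, being Stein is a property of the topological space $|Y|$.

\subsection{Comparison with existing results}
The algebraic problem is solved in \cite{KLOS} for normal projective varieties of dimension $\geq 2$ over uncountable fields of characteristic $0$. Castle and O'Gorman \cite{CO} recently extended this to quasi-projective varieties over uncountable algebraically closed fields, using model theory. These results do not apply to a non-compact complex space, even to $\C^2$: an analytic Zariski homeomorphism has no reason to preserve algebraic curves, and most of them do not. We have not found the non-compact case of Question \ref{Q} treated in the literature.

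The classical reconstruction theorems in complex analysis start from richer data. A Stein space is determined by its algebra of holomorphic functions (Bers \cite{Bers}, Forster \cite{Forster}, Benoist \cite{Benoist}) and, in the normal case, by its field of meromorphic functions (Iss'sa \cite{Isssa}). Eremenko \cite{Eremenko}, Merenkov \cite{Merenkov} and Andrist \cite{Andrist} prove that certain domains and Stein spaces are determined by their semigroups of holomorphic self-maps. They too show that an abstract bijection is holomorphic or antiholomorphic, but they know in advance that it conjugates holomorphic self-maps to holomorphic self-maps.

\subsection{Strategy of proof}
A Zariski homeomorphism $\Phi$ preserves relatively compact sets. So, given a small open set $V\subset Y$, the set $\Phi^{-1}(V)$ lies in a compact set $K$. By admissibility we can map $K$ to $\PP^n$ so as to miss an open set $\Omega$. A line and a hyperplane which meet in $\Omega$ then give a curve and a hypersurface in $Y$ which do not meet in $V$. We play these non-incidences against the persistence of intersections of analytic sets.

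Section \ref{Proof} carries this out in three steps. A Baire category argument first shows that $\Phi^{-1}$ is continuous on some open set (Proposition \ref{Start}). We then propagate continuity along curves, to the complement of an analytic subset (Proposition \ref{Spread}). The difficulty here is that the images of a holomorphic family of curves are not known to form a continuous family; Lemma \ref{Tube} gets around this. Finally we cross the remaining analytic subset (Subsection \ref{End}).

Wherever $\Phi$ is a homeomorphism, we apply a local statement proved in Section \ref{Local}: a homeomorphism which takes complex hyperplanes to analytic sets is holomorphic or antiholomorphic. Its proof is an infinitesimal version of the construction of scalars from similar triangles, which goes back to von Staudt and Hilbert and underlies the fundamental theorem of projective geometry.

The idea of following the images of a pencil, and of extracting a bounded subfamily from an uncountable one, is already present in the topological pencils of \cite{KLOS} and in \cite{CO}. Combining the theorems of Baire and Montel goes back to Osgood \cite{Osgood}, and Lemma \ref{Disc} is a form of the continuity principle of Hartogs. Standard facts on complex spaces can be found in \cite{Chirka, GR, GRStein}.

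We leave open whether the assumption $\dim Y=n$ is needed for a general $Y$, and whether Theorem \ref{Main} holds for all non-compact spaces whose meromorphic functions separate points.

\section{Analytic subsets and linear systems}

\subsection{Some topological observations}

\begin{lemm}\label{Bounded}
A Zariski homeomorphism preserves irreducible analytic subsets, irreducible components, closed discrete subsets and relatively compact subsets.
\end{lemm}

\begin{proof}
Irreducibility is defined in terms of $|X|$, and the components of an analytic set are its maximal irreducible analytic subsets. A set is closed and discrete if and only if all its subsets are analytic. A set is relatively compact if and only if it contains no infinite closed discrete subset of the ambient space.
\end{proof}

\begin{rema}\label{Sharp}
Let $X$, $Y$ be non-compact connected complex manifolds of positive dimension whose proper analytic subsets are all discrete. Exhaust them by compact sets whose successive differences have the cardinality of the continuum, and match these differences by arbitrary bijections. This gives a Zariski homeomorphism $X\to Y$. The construction applies to all open Riemann surfaces. By the Remmert--Stein theorem, it also applies to the complement of a point in a two-dimensional complex torus containing no curves. So Theorem \ref{Main} fails for $n=1$, and it fails if admissibility is replaced by non-compactness.
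\end{rema}

\subsection{Admissible spaces}

\begin{prop}\label{Examples}
A connected normal complex space $X$ of dimension $n\geq 2$ is admissible in each of the following cases:
\begin{itemize}
\item[(i)] the holomorphic functions on $X$ separate points;
\item[(ii)] $X$ is a non-compact open subset of a projective variety.
\end{itemize}
\end{prop}

\begin{proof}
Let $K\subset X$ be compact.

(i) The analytic sets $\{(x,x'):f(x)=f(x')\}$, for $f\in\OO(X)$, intersect in the diagonal. By the Noetherian property of analytic sets, finitely many of them already do so over $K\times K$. Let $E\subset\OO(X)$ be spanned by the corresponding functions and the constant $1$.

(ii) We may assume that the projective variety $\overline X$ is irreducible and normal. The open set $\overline X\setminus K$ is non-empty. Let $A$ be a very ample line bundle on $\overline X$. By Bertini's theorem, there are sections $\tau_1,\dots,\tau_{n-1}$ of $A$ which cut out a smooth irreducible curve $C$ with $U:=C\setminus K\neq\emptyset$. Let $g$ be the genus of $C$.

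Every line bundle of large degree on $C$ has a section whose zeros all lie in $U$. This is clear if $g=0$. If $g>0$, Jacobi inversion shows that the image of $U^g$ in $\Pic^g(C)$ contains a non-empty open set. As $\Pic^0(C)$ is a compact connected group, the $k$-fold sum of this open set is all of $\Pic^{kg}(C)$ for some $k$. Adding copies of a point of $U$ gives all larger degrees.

Take such a section of $A^m|_C$. For $m$ large it extends to a section $\tau$ of $A^m$ on $\overline X$. Then $\tau_1^m,\dots,\tau_{n-1}^m,\tau$ have no common zero on $K$, and we let $E$ be the restriction of $H^0(\overline X,A^m)$ to $X$.
\end{proof}

\subsection{Reconstructing Stein spaces}
For $x\in X$, let $\mathfrak m_x\subset\OO(X)$ be the ideal of functions vanishing at $x$.

\begin{coro}\label{Stein}
Let $X$, $Y$ be connected normal Stein spaces with $\dim X\geq 2$. Let $\theta$ be either a homeomorphism $\Spec\OO(X)\to\Spec\OO(Y)$, or an isomorphism between the lattices of ideals of $\OO(X)$ and $\OO(Y)$. Then there is a unique $\Phi\in\Isom^{\pm}(X,Y)$ such that $\theta(\mathfrak m_x)=\mathfrak m_{\Phi(x)}$ for all $x\in X$.
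\end{coro}

\begin{proof}
As $X$ is Stein and finite-dimensional, there are finitely many functions which have $x$ as their only common zero and generate the maximal ideal of the local ring at $x$. By Cartan's Theorem B they generate $\mathfrak m_x$. By the same theorem, finitely many functions without a common zero generate the unit ideal. Hence the $\mathfrak m_x$ are exactly the closed points of $\Spec\OO(X)$ with quasi-compact complement. They are also exactly the finitely generated maximal ideals, and an ideal is finitely generated if and only if it is a compact element of the lattice of ideals. The same holds for $Y$, so $\theta$ induces a bijection $\Phi:X\to Y$.

By Theorem A, the analytic subsets of $X$ are the sets $\{x:I\subset\mathfrak m_x\}$, where $I$ is an ideal. So $\Phi$ is a Zariski homeomorphism. The case (i) of Proposition \ref{Examples} holds, with the same proof, in every positive dimension. Hence $X$ and $Y$ are admissible, and Theorem \ref{Main} applies.
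\end{proof}

\section{Proof of Theorem \ref{Main}}\label{Proof}

\subsection{Notation}\label{Notation}
Let $X$ be admissible of dimension $n\geq 2$, let $Y$ be normal, and let $\Phi:X\to Y$ be a Zariski homeomorphism with inverse $\Psi$. Since $X$ is irreducible, so is $Y$. We write $\Delta\subset\C$ for the unit disc. A \emph{disc} in a complex space is a holomorphic map from a neighbourhood of $\overline\Delta$.

Let $K\subset X$ be compact with non-empty interior, and fix $E$ as in Definition \ref{Adm}. Let $\Pi_K\subset E^{n+1}$ be the set of tuples $\pi=(\sigma_0,\dots,\sigma_n)$ without a common zero on $K$ such that the induced map, also denoted by $\pi$, satisfies $\pi(K)\neq\PP^n$. The set $\Pi_K$ is open, and it is non-empty by (A2). For $\pi\in\Pi_K$ we use the following notation.
\begin{itemize}[leftmargin=*]
\item $\Omega_\pi:=\PP^n\setminus\pi(K)$, a non-empty open set.
\item For a linear subspace $\Lambda\subset\PP^n$, the analytic set $X_\Lambda\subset X$ is obtained by substituting $\sigma_0,\dots,\sigma_n$ in the linear equations of $\Lambda$. Thus $X_\Lambda\cap K=\pi^{-1}(\Lambda)\cap K$.
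\item $\Sigma_\pi\subset X$ is the complement of the set of regular points where $\pi$ is defined and locally biholomorphic.
\end{itemize}
On $X_{\reg}$, the set $\Sigma_\pi$ is the zero set of the Jacobian section of $\Omega^n_X\otimes L^{n+1}$. Since $\Sing X$ has codimension $\geq 2$, the Remmert--Stein theorem shows that $\Sigma_\pi$ is analytic.

\begin{lemm}\label{Generic}\leavevmode
\begin{itemize}
\item[(i)] For $x\neq x'$ in $K$, the condition $\pi(x)\neq\pi(x')$ is open and dense in $\Pi_K$.
\item[(ii)] For $a$ in the interior of $K$, the set of $\pi$ such that $a$ is isolated in its fibre is dense in $\Pi_K$. For such $\pi$ one has $\Sigma_\pi\neq X$.
\end{itemize}
\end{lemm}

\begin{proof}
By (A1), the condition in (i) is the non-vanishing of a matrix of minors which is not identically zero on $E^{n+1}$. For (ii), change coordinates in $\PP^n$ so that $\sigma_1,\dots,\sigma_n$ vanish at $a$. For $i=1,\dots,n$ in turn, use (A1) to perturb $\sigma_i$, among the sections vanishing at $a$, so that it vanishes on no irreducible component through $a$ of $\{\sigma_1=\dots=\sigma_{i-1}=0\}$. Then $\pi$ is finite near $a$, hence locally biholomorphic somewhere.
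\end{proof}

\begin{lemm}\label{Dim}
Every irreducible analytic $A\subset X$ satisfies $\dim\Phi(A)\geq\dim A$. If $\dim Y=n$, equality holds when $A$ is a hypersurface, and when $A$ is the component of some $X_\Lambda$ through a point outside $\Sigma_\pi$.
\end{lemm}

\begin{proof}
If $\dim A=d>0$, apply (A1) to two points of $A$. This gives an irreducible analytic subset of $A$ of dimension $d-1$. By induction, $A$ is the top of a chain of $d+1$ irreducible sets. The image of this chain gives the inequality. In the two special cases the chain extends to a chain of $n+1$ irreducible sets ending with $X$; in the second case, use a flag of linear subspaces containing $\Lambda$. This forces equality.
\end{proof}

\noindent If $Y$ is admissible, the inequality applies to both $\Phi$ and $\Psi$, so $\dim Y=n$. This accounts for the last sentence of Theorem \ref{Main}, and from now on we assume $\dim Y=n$.

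Let $W\subset X_{\reg}$ be the largest open set such that $\Phi(W)$ is an open subset of $Y_{\reg}$ on which $\Psi$ is continuous. By invariance of domain, $\Phi:W\to\Phi(W)$ is a homeomorphism. Near a point of $W\setminus\Sigma_\pi$, the map $\pi$ is a chart in which the sets $X_H$, for $H$ a hyperplane, are the affine hyperplanes. So Proposition \ref{Hyperplanes} below gives:
\begin{equation}\label{pm}
\text{$\Phi$ is holomorphic or antiholomorphic near every point of $W\setminus\Sigma_\pi$.}
\end{equation}

\subsection{Recollection on limits of analytic sets}
We use Bishop's theorem in the following form \cite{Bishop}, \cite[\S 15.5]{Chirka}. Let $(R_j)$ be a sequence of analytic curves in a ball $V\subset\C^n$ with bounded areas. Then a subsequence converges, as a sequence of closed subsets of $V$, to an analytic subset of $V$ which is empty or of pure dimension $1$.

The next lemma will be our test for continuity.

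\begin{lemm}\label{Disc}
Let $V\subset Y_{\reg}$ be a coordinate ball with $\Psi(V)\subset K$, let $\pi\in\Pi_K$, and let $\delta$ be a disc in $V$ with centre $b=\delta(0)$. Suppose that a compact set $Q\subset\PP^n$ contains $\pi\Psi(\delta(\overline\Delta))$ and $\pi\Psi(N)$, where $N\subset V$ is a neighbourhood of $\delta(\partial\Delta)$. If $y_j\to b$ and $\Psi(y_j)\to x$, then every hyperplane through $\pi(x)$ meets $Q$.
\end{lemm}

\begin{proof}
Suppose that $H\ni\pi(x)$ misses $Q$. Choose hyperplanes $H_j\to H$ with $\pi\Psi(y_j)\in H_j$. For $j$ large, $H_j$ misses $Q$. Hence $\Phi(X_{H_j})$ contains $y_j$ and misses $\delta(\overline\Delta)\cup N$. By Lemma \ref{Dim} it has pure codimension $1$, so on the ball $V$ it is the zero set of a holomorphic function $h_j$. For $j$ large and $0\leq\tau\leq1$, the function
$$\xi\longmapsto h_j\big(\delta(\xi)+\tau(y_j-b)\big)$$
is defined on $\overline\Delta$ and has no zero on $\partial\Delta$. Its number of zeros in $\Delta$ is therefore independent of $\tau$. But it has none for $\tau=0$, and it vanishes at $\xi=0$ for $\tau=1$.
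\end{proof}

\subsection{Finding an open set of continuity}

\begin{prop}\label{Start}
The set $W$ is non-empty.
\end{prop}

\begin{proof}
Fix a non-empty relatively compact open set $V\subset Y_{\reg}$. By Lemma \ref{Bounded}, there is a compact $K$ whose interior contains $\Psi(V)$. For $\pi\in\Pi_K$ with $\Sigma_\pi\neq X$ and $o\in\Omega_\pi$, let $p_{\pi,o}:K\to\PP^{n-1}$ send $a$ to the line through $o$ and $\pi(a)$.

\medskip
\noindent\emph{Step 1: finitely many of the maps $p_{\pi,o}$ separate the points of $K$.} By (A1), $K$ embeds in $\PP(E^\vee)$. Each $p_{\pi,o}$ is the restriction of a linear projection given by an $n$-tuple in $E^n$. By Lemma \ref{Generic} (ii), the tuples which occur are dense in a non-empty open subset of $E^n$. For each tuple, consider the Zariski closed set of pairs in $\PP(E^\vee)^2$ at which the $2\times n$ matrix of values has rank $\leq1$. As $n\geq2$, these sets intersect in the diagonal. By noetherianity, finitely many of them do.

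\medskip
\noindent\emph{Step 2: every non-empty open $V_0\subset V$ contains a non-empty open set on which $p_{\pi,o}\circ\Psi$ is continuous.} The analytic set $\Phi(\Sigma_\pi)$ is nowhere dense. So we may assume that $V_0$ misses it and is a relatively compact ball in a chart. For $y\in V_0$, let $\ell_y:=p_{\pi,o}(\Psi(y))$, and let $D_y$ be the component of $X_{\ell_y}$ through $\Psi(y)$. By Lemma \ref{Dim}, $\Phi(D_y)$ is a curve through $y$. Its area in $V_0$ is finite. By Baire's theorem, there is an integer $m$ such that the set $F$ of those $y$ for which this area is at most $m$ is dense in a non-empty open set $V_1\subset V_0$.

We claim that if $y_j\in F$, $y_j\to y\in V_1$ and $\ell_{y_j}\to\ell$, then $\ell=\ell_y$. Suppose not, and set $a=\Psi(y)$, so that $\pi(a)\notin\ell$. By Bishop's theorem, we may assume that the curves $R_j:=\Phi(D_{y_j})\cap V_0$ converge to a curve $R\ni y$. On each of the finitely many components of $R$ through $y$, choose a point $b_i$ with $\pi\Psi(b_i)\neq\pi(a)$. This is possible because the fibres of $\pi$ outside $\Sigma_\pi$ are countable.

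There is a hyperplane through $\pi(a)$ which meets $\ell$ only at $o$. Perturbing it, we get a hyperplane $H\ni\pi(a)$ which contains none of the $\pi\Psi(b_i)$ and meets $\ell$ in a single point of $\Omega_\pi$. For $j$ large, $H\cap\ell_{y_j}\subset\Omega_\pi$. Since $\Psi(V_0)\subset K$, the hypersurface $\Phi(X_H)$ misses $R_j$.

On the other hand, $y$ is an isolated point of $\Phi(X_H)\cap R$. Let $h$ be a local equation of $\Phi(X_H)$, and let $B$ be a small ball around $y$ such that $h$ has no zero on $R\cap\partial B$. There is $c>0$ such that $|h|\geq c$ on $R_j\cap\partial B$ for $j$ large. The maximum principle for $1/h$ on $R_j\cap B$ gives $|h(y_j)|\geq c$. This contradicts $h(y_j)\to h(y)=0$, and proves the claim.

Since $F$ is dense in $V_1$ and $\PP^{n-1}$ is compact, the claim shows that, over $V_1$, the graph of $y\mapsto\ell_y$ is the closure of its part over $F$. Hence this graph is closed and the map is continuous on $V_1$.

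\medskip
Apply Step 2 successively to the maps of Step 1. Together they embed the compact set $K$, so $\Psi$ is continuous on a non-empty open set $V_2\subset V$. We may assume that $V_2$ misses $\Phi(\Sing X)$. Then $\Psi(V_2)$ is open by invariance of domain, so it is contained in $W$.
\end{proof}

\subsection{Propagating continuity along curves}
A \emph{box} in a complex $n$-manifold $M$ is an open set $P$ together with a biholomorphism $P\simeq\Delta\times\Delta^{n-1}$. An analytic curve $C\subset M$ is \emph{horizontal} in $P$ if $C\cap P$ is the graph of a holomorphic map $\Delta\to\frac12\overline\Delta{}^{\,n-1}$.

\begin{lemm}\label{Tube}
Let $S\subset\C^{n-1}$ be a non-empty open set, and let $(C_s)_{s\in S}$ be pairwise disjoint irreducible analytic curves in $M$. Suppose that they are all horizontal in one box $P_0$, with graphs depending continuously on $s$. For each $s$, let $T_s$ be a compact subset of the regular locus of $C_s$. Then there is $s\in S$ such that $\bigcup_{s'\in S}C_{s'}$ is a neighbourhood of $T_s$.
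\end{lemm}

\begin{proof}
Take a countable atlas and apply affine changes of coordinates with Gaussian rational coefficients. This gives a countable family of boxes such that every regular point of every curve lies in a box of the family in which that curve is horizontal. Fix also a countable basis of relatively compact open sets of $M$.

The regular locus of $C_s$ is connected. So for each $s$ we can choose:
\begin{itemize}
\item boxes $P_1,\dots,P_m$ of the family which cover $T_s$ and in which $C_s$ is horizontal;
\item for each $i\geq1$, an index $0\leq k(i)<i$ and a compact set $K_i\subset P_i\cap P_{k(i)}$ which meets $C_s$ and is the closure of a member of the basis.
\end{itemize}
There are countably many possible choices. By Baire's theorem, a single choice serves for all $s$ in a set $S_1$ which is dense in a non-empty open set $S_2\subset S$. For $s\in S_1$, write $C_s\cap P_i$ as the graph of $\varphi_{i,s}$.

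Let $s\in S_2$ and let $s_j\to s$ with $s_j\in S_1$. By Montel's theorem, along a subsequence each $\varphi_{i,s_j}$ converges locally uniformly. Let $\Gamma_i\subset P_i$ be the graph of the limit. It is the set of limit points in $P_i$ of the curves $C_{s_j}$. Hence
$$\Gamma_i\cap P_{k(i)}=\Gamma_{k(i)}\cap P_i,$$
and this set is non-empty because $K_i$ is compact. Moreover $\Gamma_0=C_s\cap P_0$. By induction on $i$ and the identity principle, $\Gamma_i$ is contained in $C_s$ and does not depend on the sequence $(s_j)$.

Thus $s\mapsto\varphi_{i,s}$ extends continuously from $S_1\cap S_2$ to $S_2$, and the graph of $\varphi_{i,s}$ lies in $C_s$. The map
$$S_2\times\Delta\longrightarrow P_i,\qquad(s,\zeta)\longmapsto(\zeta,\varphi_{i,s}(\zeta))$$
is continuous, and it is injective because the curves are disjoint. By invariance of domain its image is open. So every $s\in S_1\cap S_2$ has the required property.
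\end{proof}

\begin{prop}\label{Spread}
Let $G\subset X$ be a connected relatively compact open set which meets $W$. There is a proper analytic subset $\Sigma\subset X$ such that $G\setminus\Sigma\subset W$ and $\Phi$ is holomorphic or antiholomorphic on $G\setminus\Sigma$.
\end{prop}

\begin{proof}
By Lemma \ref{Bounded}, there is a compact $K\supset G$ which contains the image under $\Psi$ of a neighbourhood of $\Phi(G)$. Choose $\pi\in\Pi_K$ with $\Sigma_\pi\neq X$, and set $\Sigma:=\Sigma_\pi\cup\Psi(\Sing Y)$. Since $X$ is normal, $G\setminus\Sigma$ is connected. It meets $W$. In view of \eqref{pm}, it suffices to show that every $a_0\in(G\setminus\Sigma)\cap\overline W$ lies in $W$.

Choose $n$ points of $\Omega_\pi$ which span $\PP^n$ together with $\pi(a_0)$. Take affine coordinates in which $\pi(a_0)$ is the origin and these points are the points at infinity of the axes. Then every line parallel to an axis meets $\Omega_\pi$. Let $B\subset G\setminus\Sigma$ be a neighbourhood of $a_0$ which $\pi$ identifies with a polydisc.

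\medskip
\noindent\emph{Claim.} If $a\in B$ and $a_1\in B\cap W$ differ in exactly one coordinate, then $\Psi$ is continuous at $b:=\Phi(a)$.

\medskip
Granting the claim, fix $i$ and let $B_i$ be the set of points of $B$ which agree with some point of $B\cap W$ outside the $i$-th coordinate. It is open, and $\Psi$ is continuous at every point of $\Phi(B_i)$. Hence $\Phi(B_i)$ is open and $B_i\subset W$. This holds for all $i$, and $B\cap W\neq\emptyset$. So $B\subset W$, as required.

We prove the claim. Let $V\subset Y_{\reg}$ be a coordinate ball around $b$ with $\Psi(V)\subset K$. If the claim fails, there is a sequence $y_j\to b$ with $\Psi(y_j)\to x\in K$ and $x\neq a$. The following properties persist under small perturbations of $\pi$ and of $a_1\in W$:
\begin{itemize}
\item $\pi$ maps an open set containing $a$ and $a_1$ biholomorphically onto a neighbourhood of the segment $[\pi(a),\pi(a_1)]$;
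\item the line $\ell_0$ through $\pi(a)$ and $\pi(a_1)$ meets $\Omega_\pi$.
\end{itemize}
By Lemma \ref{Generic} (i), we may perturb $\pi$ so that $\pi(x)\neq\pi(a)$. We may then move $a_1$ so that $\pi(x)\notin\ell_0$. Choose a hyperplane $H\ni\pi(x)$ which meets $\ell_0$ in a single point of $\Omega_\pi$.

Take affine coordinates $z_1,\dots,z_n$ with $\pi(a)=0$ and $\pi(a_1)=(1,0,\dots,0)$. For $s$ in a small polydisc $S\subset\C^{n-1}$ around $0$, let $\ell_s$ be the line through $0$ and $(1,s)$. If $S$ is small enough, the compact set
$$Q:=\bigcup_{s\in\overline S}\ell_s\setminus\Omega_\pi$$
misses $H$, and the segment $[0,(1,s)]$ lifts to a path in $X\setminus\Sigma_\pi$ from $a$ to a point near $a_1$. Let $D_s$ be the component of $X_{\ell_s}$ containing this path. Two distinct curves $D_s$ meet only inside $Z:=X_{\{0\}}$, and none is contained in $Z$. By Lemma \ref{Dim}, the sets
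$$C_s:=\Phi(D_s)\cap M,\qquad\text{where } M:=Y_{\reg}\setminus\Phi(Z),$$
are pairwise disjoint irreducible curves in $M$.

By \eqref{pm}, the functions $z_1-1,z_2/z_1,\dots,z_n/z_1$, or their conjugates, give holomorphic coordinates near $\Phi(a_1)$. After rescaling them and shrinking $S$, we get a box $P_0\subset M$ in which the $C_s$ are the graphs of constant maps depending continuously on $s$.

Each curve $\Phi(D_s)$ passes through $b$. Parametrizing one of its branches, we get a disc $\delta_s$ in $\Phi(D_s)\cap V$ with centre $b$ such that $T_s:=\delta_s(\partial\Delta)$ lies in the regular locus of $C_s$. By Lemma \ref{Tube}, there are $s$ and a neighbourhood $N\subset V$ of $T_s$ with $N\subset\bigcup_{s'}C_{s'}$. Since $\Psi(V)\subset K$, both $\pi\Psi(N)$ and $\pi\Psi(\delta_s(\overline\Delta))$ lie in $Q$. As $H\cap Q=\emptyset$, this contradicts Lemma \ref{Disc}.
\end{proof}

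\subsection{End of the proof of Theorem \ref{Main}}\label{End}
By Proposition \ref{Start}, every compact subset of $X$ lies in an open set $G$ to which Proposition \ref{Spread} applies. The alternative between holomorphic and antiholomorphic does not depend on $G$, since any two such sets lie in a third. Replacing $Y$ by its conjugate if necessary, we assume that $\Phi$ is holomorphic on each $G\setminus\Sigma$. Its inverse $\Psi$ is then holomorphic on $\Phi(G\setminus\Sigma)$. By Lemma \ref{Bounded}, every relatively compact open subset of $Y$ is contained in some $\Phi(G)$.

It remains to prove that $\Psi$ is continuous. Indeed, it is then a proper continuous bijection, hence a homeomorphism. Riemann's extension theorem on the normal spaces $X$ and $Y$ then shows that $\Phi$ and $\Psi$ are holomorphic.

So let $b\in Y$ and $a=\Psi(b)$, and suppose that $y_j\to b$ and $\Psi(y_j)\to x\neq a$. Choose a relatively compact open neighbourhood $V$ of $b$, a set $G\supset\overline{\Psi(V)}$ with its analytic set $\Sigma$, and a compact $K\supset G$.

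\subsubsection{Regular points}
Suppose that $b\in Y_{\reg}$, and take $V$ to be a coordinate ball. By Lemma \ref{Generic}, there is $\pi\in\Pi_K$ such that $\pi(x)\neq\pi(a)$ and $a$ is isolated in its fibre. Then $\pi$ is a finite map from a neighbourhood $U$ of $a$ onto a ball $B$ centred at $\pi(a)$, and $\pi(\Sigma\cap U)$ is a proper analytic subset of $B$. Choose a line $\ell\ni\pi(a)$ which meets $\Omega_\pi$, avoids $\pi(x)$, and satisfies $\ell\cap B\not\subset\pi(\Sigma\cap U)$.

A component of $X_\ell\cap U$ through $a$ has positive dimension, so it maps onto $\ell\cap B$. Hence $X_\ell$ has a positive-dimensional component $D\ni a$ which is not contained in $\Sigma$. The set $\Phi(D)$ is irreducible of positive dimension and is not contained in $\Phi(\Sigma)$. So there is a disc $\delta$ in $\Phi(D)\cap V$ with centre $b$ whose boundary misses $\Phi(\Sigma)$.

Let $H\ni\pi(x)$ be a hyperplane meeting $\ell$ in a single point of $\Omega_\pi$. Let $Q$ be a compact neighbourhood of $\ell\setminus\Omega_\pi$ which misses $H$. Then $\pi\Psi(\delta(\overline\Delta))\subset\ell\setminus\Omega_\pi$. Since $\Psi$ is continuous on $V\setminus\Phi(\Sigma)$, the map $\pi\Psi$ sends a neighbourhood of $\delta(\partial\Delta)$ into $Q$. This contradicts Lemma \ref{Disc}.

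Thus $\Psi$ is continuous on $Y_{\reg}$, and therefore holomorphic there.

\subsubsection{Singular points}
Now let $b$ be arbitrary. By (A1), there are $\sigma,\sigma_0\in E$ with $\sigma(a)=0$, $\sigma(x)\neq0$ and $\sigma_0(a)\neq0$. Shrink $V$ so that it misses the closed set $\Phi(\{\sigma_0=0\})$. The function $g:=(\sigma/\sigma_0)\circ\Psi$ is defined on $V$ and holomorphic on $V\cap Y_{\reg}$. By normality, its restriction to $V\cap Y_{\reg}$ extends to a holomorphic function $\tilde g$ on $V$.

Let $y\in V$ and $c=\tilde g(y)$. The set $\{\tilde g=c\}$ has codimension at most $1$ at each of its points, whereas $\Sing Y$ has codimension at least $2$. So $y$ is a limit of regular points at which $g=c$. These points lie in the closed set $\Phi(\{\sigma=c\sigma_0\})$, hence so does $y$. This shows that $g=\tilde g$ on $V$. In particular $g(y_j)\to g(b)=0$, which is incompatible with $\Psi(y_j)\to x$ and $\sigma(x)\neq0$. \qed

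\section{Homeomorphisms taking hyperplanes to analytic sets}\label{Local}

\noindent This section is independent of the previous ones.

\begin{prop}\label{Hyperplanes}
Let $n\geq2$, and let $\Phi:W\to U$ be a homeomorphism between domains in $\C^n$. Suppose that $\Phi(H\cap W)$ is analytic in $U$ for every complex affine hyperplane $H$. Then $\Phi$ is holomorphic or antiholomorphic.
\end{prop}

\noindent For a complex affine subspace $A$, write $A':=\Phi(A\cap W)$. This is an intersection of analytic sets, hence analytic. By invariance of domain it has pure dimension $\dim A$. Fix $x\in W$ and set $y=\Phi(x)$.

\subsection{Tangents and secants}

\begin{lemm}\label{Transverse}
If a hyperplane $H$ and a line $D$ meet only at $x$, then $H'$ and $D'$ are smooth at $y$ and meet transversally there.
\end{lemm}

\begin{proof}
Let $h$ be a reduced equation of $H'$ on a ball $V$ around $y$. The curve $D'$ is a topological surface, so it has a single branch at $y$. Let $\gamma:\Delta\to D'\cap V$ be the normalization of a neighbourhood of $y$ in $D'$, with $\gamma(0)=y$. The function $h\circ\gamma$ vanishes only at $0$, say to order $e$.

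Let $B$ be a neighbourhood of $x$ which is the product of a ball in $H$ and a disc in $D$, so small that $\Phi(B)\subset V$ and $\Phi(B\cap D)\subset\gamma(\Delta)$. The winding number of $h\circ\Phi$ defines a homomorphism $\pi_1(B\setminus H)\to\Z$. The group $\pi_1(B\setminus H)$ is generated by a loop in $D$, so the image lies in $e\Z$. But the open set $\Phi(B)$ contains a point of $H'$ where $dh\neq0$, and a small loop around $H'$ at that point has winding number $1$. Hence $e=1$, which is the assertion.
\end{proof}

\noindent For $v\in\C^n\setminus\{0\}$, let $L_v\subset\C^n$ be the tangent line of $(x+\C v)'$ at $y$.

\begin{lemm}\label{Secant}
If $u,v$ are linearly independent, then $L_u\neq L_v$. If $p,q\to x$ with $q-p\in\C^\times v$, then the line spanned by $\Phi(q)-\Phi(p)$ tends to $L_v$.
\end{lemm}

\begin{proof}
Let $\lambda$ be a non-zero linear form, let $H_c:=\{\lambda=\lambda(x)+c\}$, and let $D$ be a line through $x$ not contained in $H_0$. By Lemma \ref{Transverse}, there are holomorphic coordinates $(\zeta,w)$ on a neighbourhood of a closed polydisc $\overline P$ centred at $y$ such that $H_0'=\{w=0\}$ and $D'=\{\zeta=0\}$.

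By the continuity of $\Phi^{-1}$, the supremum of $|w|$ on $H_c'\cap\overline P$ tends to $0$ with $c$. So for $c$ small, $H_c'\cap P$ is a finite branched cover of the $\zeta$-polydisc. It meets $D'$ in exactly one point, and transversally by Lemma \ref{Transverse} applied at that point. Hence it is a graph $w=\varphi_c(\zeta)$, with $\varphi_c\to0$ uniformly. By the Cauchy estimates, if $p\neq q$ tend to $x$ with $\lambda(p)=\lambda(q)$, then every limit of the lines spanned by $\Phi(q)-\Phi(p)$ lies in the tangent space $T_yH_0'$.

Now let $v_1,\dots,v_n$ be a basis of $\C^n$. Let $T_i$ be the tangent space at $y$ to the image of the hyperplane through $x$ spanned by the $v_k$, $k\neq i$. Then $L_{v_k}\subset T_i$ for $k\neq i$, and $L_{v_i}\not\subset T_i$ by Lemma \ref{Transverse}. So the lines $L_{v_i}$ are independent and $\bigcap_{i\neq1}T_i=L_{v_1}$. Both assertions follow.
\end{proof}

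\subsection{Recovering multiplication by $i$}
For $v\neq0$ and $t\in\C^\times$, set
$$\delta_v(p,t):=\Phi(p+tv)-\Phi(p).$$

\begin{lemm}\label{Scalar}
There is $\varepsilon(x)\in\{i,-i\}$ such that, for every $v\neq0$,
$$\delta_v(p,it)=\varepsilon(x)\,\delta_v(p,t)+o\big(|\delta_v(p,t)|\big)\qquad\text{as }(p,t)\to(x,0).$$
\end{lemm}

\begin{proof}
All limits are taken as $(p,t)\to(x,0)$. For each line $\C v$, choose a linear form $\alpha$ which is non-zero on $L_v$, and set $d_v:=\alpha\circ\delta_v$. By Lemma \ref{Secant}, $\delta_v/d_v$ tends to a non-zero vector of $L_v$.

Let $u,v$ be independent. The lines $L_u$, $L_v$, $L_{v-u}$ are distinct, so there is a linear form $\mu$ which vanishes on $L_{v-u}$ but not on $L_u$ or $L_v$. The vector $\delta_v-\delta_u=\Phi(p+tv)-\Phi(p+tu)$ is the image of the third side of a triangle. Lemma \ref{Secant} gives
$$\mu(\delta_v)-\mu(\delta_u)=o\big(|\delta_u|+|\delta_v|\big)=o\big(|\mu(\delta_u)|+|\mu(\delta_v)|\big).$$
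Hence $\mu(\delta_v)/\mu(\delta_u)\to1$, and $d_v/d_u$ has a limit in $\C^\times$. Passing through a third vector, we see that this also holds when $u$ and $v$ are proportional.

Since $d_{\lambda v}(p,t)=d_v(p,\lambda t)$, the limit
$$\chi(\lambda):=\lim\frac{d_v(p,\lambda t)}{d_v(p,t)}\in\C^\times$$
exists for every $\lambda\in\C^\times$. It is multiplicative in $\lambda$. It does not depend on $v$, because $d_v/d_u$ has the same limit after $t$ is replaced by $\lambda t$.

Put $q=p+tv$. Then $(q,t)\to(x,0)$, and
$$d_v(p,2t)=d_v(p,t)+d_v(q,t),\qquad d_v(q,-t)=-d_v(p,t).$$
Therefore $\chi(2)=1-\chi(-1)$. As $\chi(2)\neq0$ and $\chi(-1)^2=1$, we get $\chi(-1)=-1$. So $\varepsilon(x):=\chi(i)$ equals $i$ or $-i$, and it has the required property.
\end{proof}

\subsection{End of the proof}
The estimate of Lemma \ref{Scalar} involves all $p$ near $x$, so $\varepsilon$ is locally constant on $W$, hence constant. Replacing $\Phi$ by its conjugate if necessary, we assume $\varepsilon=i$. By compactness, the estimate holds as $t\to0$, uniformly for $p$ in any compact subset of $W$. The next lemma, which is in the spirit of Menchoff's theorem \cite{Menchoff}, then shows that $\Phi$ is holomorphic on every complex line. Being continuous, $\Phi$ is holomorphic. This proves Proposition \ref{Hyperplanes}.

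\begin{lemm}
Let $h:\Delta\to\C^n$ be continuous. Suppose that
$$h(\zeta+it)-h(\zeta)=i\big(h(\zeta+t)-h(\zeta)\big)+o\big(|h(\zeta+t)-h(\zeta)|\big)$$
as the real number $t$ tends to $0$, locally uniformly in $\zeta$. Then $h$ is holomorphic.
\end{lemm}

\begin{proof}
Fix a smooth function $\eta$ with compact support in $\Delta$. For small $t>0$, triangulate the plane by the triangles $(\zeta,\zeta+t,\zeta+it)$ and $(\zeta,\zeta-t,\zeta-it)$, with $\zeta\in t\Z[i]$. Near the support of $\eta$, let $h_t$ be the piecewise affine function which agrees with $h$ at the vertices. Then $h_t\to h$ uniformly there. On each triangle, the hypothesis gives
$$2|\bar\partial h_t|\leq\epsilon_t\big(|\partial h_t|+|\bar\partial h_t|\big),\qquad\epsilon_t\to0.$$
So $|\bar\partial h_t|\leq\epsilon_t|\partial h_t|$ for $t$ small.

Every compactly supported Lipschitz function $f$ satisfies $\|\partial f\|_{L^2}=\|\bar\partial f\|_{L^2}$. Applying this to the components of $\eta h_t$, we get a constant $C$, independent of $t$, such that
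$$\|\eta\,\partial h_t\|_{L^2}\leq\|\eta\,\bar\partial h_t\|_{L^2}+C\leq\epsilon_t\|\eta\,\partial h_t\|_{L^2}+C.$$
Hence $\|\eta\,\partial h_t\|_{L^2}$ stays bounded and $\|\eta\,\bar\partial h_t\|_{L^2}\to0$. Thus $\bar\partial h=0$ in the sense of distributions, and $h$ is holomorphic by Weyl's lemma.
\end{proof}

\end{document}
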